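\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\MA}{{\rm MA}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\FS}{\omega_{FS}}
\newcommand{\reg}{{\rm reg}}
\newcommand{\cD}{\mathcal D}

\begin{document}
\title{Ancient K\"ahler-Ricci flows on Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the noncollapsed ancient solutions of the K\"ahler-Ricci flow in the first Chern class of any Fano manifold $X$, with no assumption on curvature or symmetry. They correspond one-to-one to pairs $(v,\omega_v)$, where $v$ is a special valuation on $X$ and $\omega_v$ is a (singular) K\"ahler-Ricci soliton on the center of the degeneration defined by $v$, whose vector field is opposite to that degeneration. In particular, the limit at $t=-\infty$ is unique, and it is reached by a single degeneration at an exponential rate. As applications, we show that $\mathbb CP^2$ carries exactly two such solutions, and we determine the invariant ones on $\mathbf G$-spherical Fano manifolds.
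\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a Fano manifold $X$ of dimension $n\ge2$, consider the normalized K\"ahler-Ricci (KR) flow
\begin{align}\label{flow}
\frac{\partial\omega_t}{\partial t}=-\Ric(\omega_t)+\omega_t,\qquad \omega_t\in2\pi c_1(X).
\end{align}
Every solution exists up to $t=+\infty$ \cite{Cao}, and its behavior there is well understood. By the Hamilton-Tian conjecture, proved in \cite{TZh,Bam1,CW} (see also \cite{WZ20}), it tends to a KR soliton on a $\mathbb Q$-Fano variety $X_\infty$. Chen-Sun-Wang \cite{CSW} obtained $X_\infty$ from $X$ by two successive degenerations, and these were characterized algebraically in \cite{HL,BLXZ}. For $\mathbf G$-spherical $X$, Wang-Zhu \cite{WZ23} described $X_\infty$ through the valuation cone and the moment polytope.

These results say where a flow line ends. We ask where a flow line can begin, and how many begin there. A solution of \eqref{flow} is \emph{ancient} if it is defined for all $t\in\mathbb R$. After rescaling, it is an ancient solution of the unnormalized flow which shrinks to a point. It is \emph{noncollapsed} if Perelman's entropy $\inf_{\tau>0}\boldsymbol\mu(\omega_t,\tau)$ is bounded below independently of $t$.

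Compact ancient Ricci flows have been classified on real surfaces \cite{DHS} and, in the noncollapsed case, in real dimension three \cite{BDS}. There the curvature is automatically nonnegative. The noncollapsed ancient KR flows with nonnegative bisectional curvature were classified by Li \cite{Li}. Without a curvature condition, examples have been constructed from unstable smooth solitons \cite{Kr} and by gluing at orbifold points \cite{DO}, and the subsequential limits at $t=-\infty$ of a noncollapsed ancient KR flow are known to be algebraic \cite{HZ}. We know of no earlier classification without such a condition.

To state ours, let $v$ be a real valuation of $\mathbb C(X)$, possibly the trivial one. It filters the ring $\mathcal R=\bigoplus_kH^0(X,K_X^{-kl})$. We call $v$ \emph{special} if, for sufficiently divisible $l$, the ring ${\rm gr}_v\mathcal R$ is generated in degree one and $X_v={\rm Proj}\,{\rm gr}_v\mathcal R$ is a $\mathbb Q$-Fano variety. Embed $X$ in $\mathbb CP^N$ by a basis $s_0,\dots,s_N$ of $\mathcal R_1$ which induces a basis of ${\rm gr}_v\mathcal R_1$, and put
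\begin{align}\label{sigma}
\sigma_t={\rm diag}\big(e^{-tv(s_0)/2},\dots,e^{-tv(s_N)/2}\big),\qquad \FS=\tfrac1l\ddb\log|z|^2 .
\end{align}
Then $\sigma_tX\to X_v$ as $t\to-\infty$, and $\sigma_t$ preserves $X_v$. Solitons on singular varieties are understood as in \cite{BW}: they have bounded potentials and are smooth on the regular part.

\begin{defi}\label{datum}
A soliton datum on $X$ is a pair $(v,\omega_v)$, where $v$ is a special valuation and $\omega_v$ is a KR soliton on $X_v$, invariant under $\sigma_{\sqrt{-1}t}$, such that $\sigma_t^*\omega_v$ solves \eqref{flow}.

An ancient solution $\omega_t$ emanates from $(v,\omega_v)$ if, as $t\to-\infty$, the graph of the potential of $(\sigma_t)_*\omega_t$ on $\sigma_tX$ converges in $\mathbb CP^N\times\mathbb R$ to the graph of the potential of $\omega_v$. Here potentials are taken relative to $\FS$ and have supremum $0$.
\end{defi}

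This does not depend on $l$ or on the basis. Indeed, if a matrix $g$ preserves the filtration, then $\sigma_tg\sigma_{-t}$ converges exponentially to the induced graded map. Our main result is

\begin{thm}\label{main}
Let $X$ be a Fano manifold.
\begin{enumerate}
\item Every noncollapsed ancient solution of \eqref{flow} emanates from a unique soliton datum $(v,\omega_v)$. The graphs converge exponentially fast. Moreover, $(X,\omega_t)\to(X_v,\omega_v)$ in the Gromov-Hausdorff topology, and smoothly on the regular part.
\item From every soliton datum there emanates exactly one noncollapsed ancient solution.
\end{enumerate}
\end{thm}

\begin{rem}\label{algebraic}
For the valuation which describes the limit $t\to+\infty$, the soliton vector field generates $\sigma_{-t}$, so the sign in Definition \ref{datum} is the opposite one. By \cite{BW,HL2,BLXZ}, the existence of $\omega_v$ is equivalent to the modified K-polystability of $X_v$ for this sign. For a fixed $v$, the solitons $\omega_v$ form the symmetric space of the reductive group of automorphisms of $X_v$ commuting with $\sigma_t$ \cite{BW}. Thus the classification is algebraic. Time translation by $s$ replaces $\omega_v$ by $\sigma_s^*\omega_v$.
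\end{rem}

In particular, the second degeneration of \cite{CSW} never occurs at $t=-\infty$. This is a parabolic counterpart of the theorem of Sun-Zhang \cite{SZ} on Calabi-Yau metrics asymptotic to smooth cones. Our first application is a K\"ahler analogue of the classification on $S^3$ in \cite{BDS}.

\begin{cor}\label{plane}
Up to automorphisms and time translation, there are exactly two noncollapsed ancient solutions of \eqref{flow} on $\mathbb CP^2$. One is the Fubini-Study metric. The other is ${\rm SO}(3)$-invariant and emanates from the KR soliton on $\mathbb P(1,1,4)$.
\end{cor}

Next let $X$ be $\mathbf G$-spherical, and let $\mathbf K\subset\mathbf G$ be a maximal compact subgroup. We use the notation of \cite{WZ23}. Thus $\Sigma$ is the set of spherical roots, $\mathcal V_{\mathbb R}=\{v:\langle v,\gamma\rangle\le0\ \forall\gamma\in\Sigma\}$ is the valuation cone, $\Delta_+$ is the moment polytope with Duistermaat-Heckman density $\pi$, and $\kappa_P$ is the weight of the canonical section of $K_X^{-1}$. For $I\subset\Sigma$, let $v_I$ be the minimizer of $\int_{\Delta_+}e^{\langle v,y-\kappa_P\rangle}\pi\,dy$ on $I^\perp$. Then
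$$\int_{\Delta_+}(y-\kappa_P)\,e^{\langle v_I,y-\kappa_P\rangle}\pi\,dy=\sum_{\gamma\in I}c_{I,\gamma}\,\gamma$$
for some real numbers $c_{I,\gamma}$.

\begin{cor}\label{spherical}
The valuations of the $\mathbf K$-invariant noncollapsed ancient solutions on $X$ are exactly those $v_I$ for which
$$c_{I,\gamma}>0\quad(\gamma\in I),\qquad \langle v_I,\gamma\rangle<0\quad(\gamma\in\Sigma\setminus I).$$
The invariant solutions with such a valuation form an affine space modeled on $I^\perp$.
\end{cor}

Collapsed solutions, such as the King-Rosenau solution, and K\"ahler classes not proportional to $c_1(X)$ are not treated here.

Let us describe the proof. When $X_v$ is singular, the curvature is unbounded as $t\to-\infty$, and the usual construction of an unstable manifold does not apply. We compare instead the potentials of flows which live on different, nearby subvarieties of $\mathbb CP^N$. The main tool is an energy inequality whose error is a power of the distance in the Hilbert scheme (Proposition \ref{energy}). It allows us to linearize the flow at a singular soliton. Existence and uniqueness then follow by an iteration with changes of gauge, in the spirit of Chiu-Sz\'ekelyhidi \cite{CS}. For part (1), we first show that the solution is torus invariant up to an exponentially small error. The $H$-functional of a torus invariant metric is at least that of the soliton, and the excess controls the speed of the flow modulo $\sigma_t$. On an ancient solution $H$ is at most its value at $-\infty$, so this speed is exponentially small.

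Section 2 proves Perelman's estimates for ancient solutions. Sections 3 and 4 contain the comparison of flows on nearby varieties. Part (1) of Theorem \ref{main} is proved in Section 5, and the proof is completed in Section 6. The corollaries are proved in Section 7.

\section{Perelman's estimates for ancient solutions}

We write $\Delta={\rm tr}_\omega\ddb$, $\Box=\partial_t-\Delta$, $R={\rm tr}_\omega\Ric$, $V=\int_X\omega^n$ and $\beta=n/(n-1)$. The Ricci potential $f$, the probability measure $m$ and the number $H\ge0$ are defined by
$$\Ric(\omega)+\ddb f=\omega,\qquad m=V^{-1}e^{-f}\omega^n,\qquad H=-\int_Xf\,dm .$$
We also regard $m$ as a Hermitian metric on $K_X^{-1}$, with curvature $\omega$. Along \eqref{flow},
\begin{align}\label{evolution}
\begin{gathered}
\partial_tm=-(f+H)m,\qquad \Box f=f+H,\\
\Box|\partial f|^2=|\partial f|^2-|f_{ij}|^2-|f_{i\bar j}|^2,\qquad \Box R=|\Ric|^2-R=|f_{i\bar j}|^2-\Delta f,\\
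\dot H=\int_X(f+H)^2dm-\int_X|\partial f|^2dm\le0 .
\end{gathered}
\end{align}
We normalize $\tau$ so that solitons have scale $1$. Perelman's monotonicity then reads
\begin{align}\label{monotone}
\boldsymbol\mu(\omega_t,\tau)\ge\boldsymbol\mu\big(\omega_{t'},1+e^{t'-t}(\tau-1)\big),\qquad t'\le t .
\end{align}
When $R$ is bounded below, a lower bound for $\boldsymbol\mu(\omega,\tau)$ on $0<\tau\le2$ is equivalent to a Sobolev inequality (cf. \cite{Zh})
\begin{align}\label{sobolev}
\|u\|_{L^{2\beta}}^2\le C\int_X\big(|\partial u|^2+(R+C)u^2\big)\omega^n .
\end{align}

\begin{defi}
A solution is $A$-bounded on an interval if, on this interval, $|f|+|\partial f|+|R|\le A$ and \eqref{sobolev} holds with $C=A$.
\end{defi}

The constants in Perelman's estimates \cite{SeT}, and in their extension by Jian-Song \cite{JS}, depend on the initial metric. For an ancient solution we have to remove this dependence.

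\begin{prop}\label{perelman}
An ancient solution is noncollapsed if and only if it is $A$-bounded on $\mathbb R$ for some $A$.
\end{prop}

\begin{proof}
The ``if'' part follows from \eqref{monotone} with $t'\to-\infty$. For the converse it suffices to consider $t\le0$, by \cite{SeT}. Since the solution is ancient, $R\ge0$.

\emph{Step 1.} We have $\Delta e^{-f}\ge(R-n)e^{-f}$ and $\int e^{-f}\omega^n=V$. The term $R$ has the good sign, so Moser iteration with \eqref{sobolev} gives $f\ge-C$. Hence $H\le C$. Fix a constant $B\ge H$ such that $F=f+B\ge1$.

\emph{Step 2.} We claim that
\begin{align}\label{weakgradient}
|\partial f|^2\le C(F^2+R).
\end{align}
Fix $t_0$ and $0<k\le1$. On $[t_0-1,t_0]$ put $w=-ke^{t_0-t}F$, $p=e^w|\partial w|^2$ and $b=1+k^2R$. Since $\Box w$ is a bounded function of $t$ alone, we have $\Box e^w\le C-p$ and
$$\Box p\le-e^w\big(|w_{ij}+w_iw_j|^2+|w_{i\bar j}|^2\big)+(2|w_{i\bar j}|+C)p\le-\frac{|\partial p|^2}{2p}+C(1+k|\Ric|)p .$$
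Also $\Box b\ge k^2|\Ric|^2-b$. The gradient terms in $\Box(p/b)$ form a negative square, so
$$\Box\frac pb\le\frac pb\Big(C+Ck|\Ric|-\frac{k^2|\Ric|^2}b\Big)\le Cp .$$
The maximum principle for $(t-t_0+1)p/b+(C+1)e^w$ gives $p\le Cb$ at time $t_0$, with $C$ independent of $k$. Taking $k=1/F(x,t_0)$ proves \eqref{weakgradient} at $(x,t_0)$.

\emph{Step 3.} We claim that $|\partial f|^2+R\le CF$. Let $\nu_t$ be a conjugate heat kernel measure based at time $1$, so that $\frac d{dt}\int u\,d\nu_t=\int\Box u\,d\nu_t$. The function $y=\int R\,d\nu_t$ satisfies $\dot y\ge y^2/n-y$, and $\Box(F-B)\ge F-B$. It follows that, for $t\le0$,
\begin{align}\label{averages}
\int(F+R)\,d\nu_t+\int_{t-1}^t\!\int|\Ric|^2d\nu_s\,ds\le C .
\end{align}
By \eqref{weakgradient}, $\frac d{dt}\int F^2d\nu_t\ge-C\int F^2d\nu_t$. Hence $\int|\partial f|^2d\nu_t\le Ce^{C|t|}$.

Let $S\ge0$ satisfy $\Box S\le2S$, and let $p>2$. Hypercontractivity \cite[Section 12]{Bam2} gives
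\begin{align}\label{hyper}
\|S\|_{L^p(\nu_t)}\le(p-1)^2\|S\|_{L^2(\nu_{t-\log(p-1)})},\qquad t\le0 .
\end{align}
We draw two consequences. First, taking $S=|\partial f|$, every $L^p(\nu_t)$-norm of $|\partial f|$ grows at most exponentially. Second, suppose that $\|S\|_{L^2(\nu_t)}\le Ce^{C|t|}$ and $\nu_t\{S>0\}\le\delta$ for all $t\le0$. By H\"older's inequality and \eqref{hyper},
$$\|S\|_{L^2(\nu_t)}\le9\delta^{1/4}\|S\|_{L^2(\nu_{t-\log3})}.$$
If $\delta$ is small in terms of $C$, iteration gives $S\equiv0$.

Put $P=|\partial f|^2-MF$ with $M\ge4B$. From $\big|\partial|\partial f|^2\big|^2\le2|\partial f|^2(|f_{ij}|^2+|f_{i\bar j}|^2)$ we get, where $P>0$,
$$\Box P\le P+MB-\frac{M^2}4+\frac{|\partial P|^2}{2|\partial f|^2}\le P+\frac{|\partial P|^2}{2P}.$$
So $S=P_+^2$ satisfies $\Box S\le2S$ and $S\le|\partial f|^4$. By \eqref{weakgradient} and \eqref{averages}, $\nu_t\{P>0\}$ is uniformly small for large $M$. Thus $P\le0$.

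Next put $Q=-\Delta f+2|\partial f|^2-M'F$ with $M'\gg M$. Where $Q>0$ we have $R-n=-\Delta f\ge M'/2$, and so $\Box Q\le Q+M'B-|f_{i\bar j}|^2\le Q$. By \eqref{averages}, the same argument applies to $S=Q_+\le R+2|\partial f|^2$. Thus $Q\le0$, which proves the claim.

\emph{Step 4.} We bound $F$ by a variant of Perelman's annulus argument. Let $V_{k,j}$ be the volume of $\{|\log F-k|\le j\}$. For a cutoff $\chi=\chi(\log F)$,
$$\int R\chi^2\omega^n=\int\big(n\chi^2+2\chi\chi'|\partial f|^2/F\big)\omega^n .$$
So \eqref{sobolev} and Step 3 give $V_{k,j-1}\le CV_{k,j}^\beta$. Given an integer $j$, there is $k\in[j,Cj]$ for which $V_{k,j}$ is less than a fixed small constant. Then $V_{k,1}\le C\exp(-\beta^{j-1})$.

If $\log F$ takes the value $k$, then by Step 3 the set $\{|\log F-k|\le1\}$ contains a ball of radius $ce^{-k/2}$ on which $R\le Ce^k$. Noncollapsing gives $V_{k,1}\ge ce^{-nk}$. This is a contradiction for $j$ large. Since $\min F\le B$, we conclude that $F\le C$.
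\end{proof}

\begin{rem}\label{forward}
Suppose that a solution on $[0,\infty)$ satisfies \eqref{sobolev} uniformly, and that $|f|+|\partial f|+|R|\le C$ at $t=0$. Then it is $A$-bounded, with $A=A(n,V,C)$. This is Perelman's theorem. In the proof above, the maximum principle gives $P,Q\le0$ directly.
\end{rem}

\section{H\"older estimates in projective space}

From now on $C$ and $a$ denote positive constants which may change from line to line. On a time interval $[0,L]$, the constant $C$ may depend on $L$, but exponents do not.

\subsection{Measures over the Hilbert scheme}
Embed $X$ in $\mathbb CP^N$ by $|K_X^{-l}|$. The $\mathbb Q$-Fano varieties in the closure of the orbit of $X$ in the Hilbert scheme form a Zariski open subset $\mathcal U$ of this closure, and $\mathcal O_Y(1)\cong K_Y^{-l}$ for $Y\in\mathcal U$. Let $d$ be the ${\rm U}(N+1)$-invariant distance on $\mathcal U$ given by a Pl\"ucker embedding. We write $\MA(\varphi)=V^{-1}(\FS+\ddb\varphi)^n$.

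The Fubini-Study metric on $K_Y^{-l}$ defines a volume form $\mu_Y$ on $Y_{\reg}$ up to a constant. We fix the constant by requiring that $\rho_Y=\FS^n/\mu_Y$ have supremum $1$. For a matrix $g$, define $g^*\varphi$ and the number $J(g,Y)$ by
\begin{align}\label{cocycle}
g^*\varphi=\varphi\circ g+\frac1l\log\frac{|gz|^2}{|z|^2},\qquad g^*(e^{-\varphi}\mu_{gY})=J(g,Y)\,e^{-g^*\varphi}\mu_Y .
\end{align}
Then $J(gg',Y)=J(g,g'Y)J(g',Y)$. If $g$ is the canonical lifting of an automorphism of $Y$ to $K_Y^{-l}$, then $J(g,Y)=1$.

Let $W_I\in H^0(Y,K_Y(n+1))$ be the Wronskians of $n+1$ of the coordinates. Up to a constant, $\rho_Y=\sum|W_I^l|^{2/l}$. Up to a common factor, the sections $w_I=W_I^l$ of $\mathcal O_Y(l(n+1)-1)$ are the only solution of the linear system $w_IW_{I'}^l=w_{I'}W_I^l$. So they depend continuously and semialgebraically on $Y$, and hence so do $\rho$ and $J$. By the {\L}ojasiewicz inequality, $\rho$ and $J$ are H\"older continuous over compact sets.

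The following argument is modeled on Berndtsson's proof of the openness conjecture.

\begin{lem}\label{alpha}
Let $Y\in\mathcal U$ be smooth, with $\mu_Y(Y)\le M$. Then every $\FS$-psh function $\psi$ on $Y$ with $\sup\psi=0$ satisfies $\mu_Y\{\psi\le-t\}\le Ce^{-at}$. The constants depend on $M$, but not on $Y$.
\end{lem}

\begin{proof}
Project $Y$ to $\mathbb CP^n$ from a center at a definite distance from $Y$. The maximum over the sheets of the weights defined by $\psi$ is a psh weight on $\mathbb CP^n$. By compactness of such weights, $\psi\ge-C$ on a subset of $Y$ of definite $\FS$-volume. This subset also has definite $\mu_Y$-measure.

By \cite{Ber}, the function $\ell(t)=-\log\big(\mu_Y(Y)^{-1}\int e^{-\max(0,\psi+t)}d\mu_Y\big)$ is convex. Since $\ell(0)=0$ and $\ell(C+1)\ge c>0$, we get $\ell(t)\ge at$ for $t\ge C+1$.
\end{proof}

\begin{lem}\label{variation}
Let $Y,Y'$ lie in a fixed compact subset of $\mathcal U$, with $d(Y,Y')\le\epsilon$. Then their Hausdorff distance is at most $C\epsilon^a$, and
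$$\Big|\int_Y\Theta-\int_{Y'}\Theta\Big|\le C\epsilon^a\|\Theta\|_{C^1}$$
for all $(n,n)$-forms $\Theta$. If moreover $Y$ and $Y'$ are limits of varieties as in Lemma \ref{alpha}, then for each $\alpha>0$ there are $C,a$ such that
\begin{align}\label{measures}
\Big|\int_Y\chi\,d\mu_Y-\int_{Y'}\chi\,d\mu_{Y'}\Big|\le C\epsilon^a\|\chi\|_{C^\alpha(\mathbb CP^N)} .
\end{align}
\end{lem}

\begin{proof}
Near $Y$, the form $\Theta$ is a finite sum of forms $\chi\,p^*\FS^n$, where $p$ is a linear projection to $\mathbb CP^n$ whose center misses $Y$. The zero-cycle $Y\cdot p^{-1}(y)$ is a continuous semialgebraic function of $(Y,y)$, so it is H\"older continuous. This proves the first two statements.

A fixed positive multiple of $\log\rho_Y$ is $\FS$-psh. By Lemma \ref{alpha} and Fatou's lemma, $\mu_Y\{\rho_Y<r\}\le Cr^a$. So $\mu_Y$ differs from $\max(\rho_Y,r)^{-1}\FS^n$ by a measure of mass $O(r^a)$, and likewise on $Y'$. Mollify the integrand and let $r$ be a small power of $\epsilon$.
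\end{proof}

\subsection{Admissible flows}
On $E_k=H^0(X,K_X^{-kl})$ we use the inner product $k^n\int|s|_m^2dm$. We need the following form of the partial $C^0$-estimate and compactness theorem of Chen-Wang \cite{CW} (see also \cite{Bam1,WZ20}). The uniformity in $k$ holds because their hypotheses are preserved when the metric and the polarization are scaled up.

\begin{thm}\label{chenwang}
Given $A$, let $l$ be sufficiently divisible. Then there is $C$ such that the following hold at time $0$ for all solutions on $X$ which are $A$-bounded on $[-2,2]$.
\begin{enumerate}
\item For every $k\ge1$, an orthonormal basis of $E_k$ satisfies $C^{-1}\le\sum|s_j|_m^2\le C$.
\item The images of $X$ under orthonormal bases of $E_1$ lie in a compact subset of $\mathcal U$. If a sequence of images converges to $Y$, and the metrics converge smoothly on $Y_{\reg}$, then the Gromov-Hausdorff limit is the metric completion of $Y_{\reg}$.
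\end{enumerate}
\end{thm}

Fix $A$, $l$ and a further constant $A'$. An \emph{admissible flow} is a solution which is $A$-bounded on $[-2,\infty)$, together with an embedding $X\cong Y\subset\mathbb CP^N$ by a basis of $E_1$ whose Gram matrix at time $0$ has condition number at most $A'$. We denote it by $x=(Y,\varphi_t)_{t\ge0}$, where
\begin{align}\label{potential}
m_t=e^{-\varphi_t}\mu_Y,\qquad \MA(\varphi)=e^{f-\varphi}\mu_Y,\qquad \dot\varphi=f+H .
\end{align}

Both $\dot\varphi$ and $\ddot\varphi$ are bounded. By Theorem \ref{chenwang}, the oscillation of $\varphi_t$ is bounded on $[-1,L]$. The parabolic Schwarz lemma then gives $\FS\le C\omega_t$ on $[0,L]$. Thus $\rho_Y\le Ce^{-\varphi}$, and it follows that
$$|\varphi_t|\le C,\qquad \mu_Y(Y)\le C .$$

The next proof uses effective finite generation at all scales. This idea was used for elliptic equations by Guo-Ko{\l}odziej-Song-Sturm \cite{GKSS}.

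\begin{prop}\label{approx}
After replacing $l$ by a multiple, there is $q$ with the following property. Let $(Y,\varphi)$ be admissible, $t\in[0,L]$ and $0<\delta<\delta_0(L)$. Then on the $\delta^q$-neighborhood of $Y$ in $\mathbb CP^N$ there is a smooth $\FS$-psh function $\psi$ such that $\|\psi\|_{C^3}\le\delta^{-3q}$ and
$$|\psi(p)-\varphi_t(y)|\le\delta\qquad\text{whenever }y\in Y,\ {\rm dist}(p,y)<\delta^q .$$
\end{prop}

\begin{proof}
A point $z$ of the cone over $Y$ is a point of $K_X^l$. It defines evaluation functionals $e_k(z)\in E_k^*$. On the unit circle bundle $S$ of $m_t$ we have $C^{-1}\le|e_k|\le C$.

Apply Skoda's division theorem \cite{Sk} to an orthonormal basis of $E_k$, with the twisting bundle $(K_X^{-1},m_t)$. By Theorem \ref{chenwang}(1), for $j\ge n+2$ the multiplication $E_k\otimes E_{(j-1)k}\to E_{jk}$ has a right inverse of norm at most $C_j$, independently of $k$. Dually,
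\begin{align}\label{skoda}
e_{jk}=T_{j,k}(e_k\otimes e_{(j-1)k}),\qquad \|T_{j,k}\|\le C_j .
\end{align}

Put $\mathbf e_k=(e_k,e_{2k},\dots,e_{(n+1)k})$. By \eqref{skoda}, $\mathbf e_{2k}=P_k(\mathbf e_k)$ for a weighted homogeneous polynomial map $P_k$ between Hilbert spaces, whose degree and multilinear components are bounded independently of $k$. In particular, the $P_k$ have a common Lipschitz constant on balls of a fixed radius.

Let $k_0=(n+1)(n+1)!$. A monomial of degree $jk_0$ in variables of degrees $1,\dots,n+1$ is a product of $j$ monomials of degree $k_0$. So, after replacing $l$ by $k_0l$, \eqref{skoda} also shows that $\mathbf e_1$ is a polynomial in $e_1$ with bounded coefficients.

For $k$ a power of $2$, composing these maps gives a homogeneous polynomial map $Q_k:\mathbb C^{N+1}\to E_k^*$ of degree $k$ which extends $e_k$. Scale the coordinates so that $|z|$ is comparable to $1$ on $S$. By induction there is $q_0$ such that
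$$|Q_k(z')-Q_k(z)|\le Ck^{q_0}|z'-z|\qquad\text{if }z\in S,\ |z'-z|\le ck^{-q_0}.$$
So $|Q_k|$ is bounded above and below on such a neighborhood of $S$. Take
$$\psi=\frac1{kl}\log\frac{|Q_k(z)|^2}{|z|^{2k}}+{\rm const},$$
with $k$ comparable to $C/\delta$, and use the Cauchy estimates.
\end{proof}

In particular, $\varphi_t$ is uniformly H\"older continuous for the distance of $\mathbb CP^N$. Since $\ddot\varphi$ is bounded, so is $f_t$, by interpolation. We extend $\varphi_0$ and $f_t$ to $\mathbb CP^N$ by the formula $\inf_{y\in Y}\{f_t(y)+C\,{\rm dist}(\cdot,y)^\alpha\}$, and we extend $\varphi_t$ by integrating $\dot\varphi=f+H$. The extensions are H\"older in space and Lipschitz in time. Two H\"older extensions differ by $O(\epsilon^a)$ at distance $\epsilon$ from $Y$, so the choice will not matter.

Any sequence of admissible flows has a subsequence along which $Y_i\to Y\in\mathcal U$ and $\varphi_i,f_i$ converge locally uniformly. Over compact subsets of $Y_{\reg}$ the metrics are uniformly equivalent to $\FS$, so the convergence there is smooth. We call $(Y,\varphi)$ a \emph{limit flow}. Formulas \eqref{measures} and \eqref{potential}, and Proposition \ref{approx}, pass to limit flows.

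Let $(Y,\varphi)$ be a limit flow and $d(Y,Y')\le\epsilon$. Let $\psi$ be given by Proposition \ref{approx}, with $\delta$ a sufficiently small fixed power of $\epsilon$. Then
\begin{align}\label{weakMA}
\int_{Y'}\chi\,\MA(\psi)=\int_Y\chi\,\MA(\varphi_t)+O\big(\epsilon^a\|\chi\|_{C^\alpha}\big).
\end{align}
Indeed, $\int_Y\chi\,(\MA(\psi)-\MA(\varphi_t))=O(\delta\|\chi\|_{C^2})$ by integration by parts. Now use Lemma \ref{variation} and mollify $\chi$.

\section{K\"ahler-Ricci flows on nearby varieties}

\subsection{An energy inequality}
For an admissible flow $x=(Y,\varphi)$ and a limit flow $x'=(Y',\varphi')$, put
$$\cD_t(x,x')=\min_{c\in\mathbb R}\|\varphi_t-\varphi'_t-c\|_{L^2(Y,m_t)} .$$
Suppose that $d(Y,Y')\le\epsilon$. Applying the same bounded linear map to both flows changes $\cD_t$ by $O(\epsilon^a)$. Since $\mu_Y\ge\FS^n$, H\"older continuity and Lelong's inequality give
\begin{align}\label{interpolation}
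{\rm osc}_Y(\varphi_t-\varphi_t')\le C\,\cD_t(x,x')^a .
\end{align}
Let $u=\varphi-\varphi'-c(t)$ on $Y$, where $c(0)$ realizes $\cD_0$ and $\dot c=c+H-H'$.

\begin{prop}\label{energy}
If $d(Y,Y')\le\epsilon$ is small, then there are functions $\tilde u_t$ on $Y$ with $|\tilde u-u|\le C\epsilon^a$ such that
$$\sup_{[0,L]}\|u\|_{L^2}+\sup_{[1,L]}\|u\|_{L^{2\beta}}+\Big(\int_0^L\|\partial\tilde u\|^2_{L^2}dt\Big)^{1/2}\le C\big(\cD_0(x,x')+\epsilon^a\big).$$
The norms are those of $(Y,\omega_t)$.
\end{prop}

\begin{proof}
On $Y$ put $\Omega=\MA(\varphi)$ and $\Omega'=e^{f'-\varphi'}\mu_Y$. By \eqref{potential}, $\Omega=e^y\Omega'$ with $y=\dot u-u$. Hence $\Omega'-\Omega\le-y\Omega'$ and $\Omega-\Omega'\le y\Omega$. Both densities have bounded logarithmic time derivative. So for $p\ge2$, the quantity $I_p=\int u_+^p\Omega'+\int u_-^p\Omega$ satisfies
\begin{align}\label{Ip}
\frac1p\dot I_p+\int_Yu|u|^{p-2}(\Omega'-\Omega)\le CI_p .
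\end{align}

Let $\psi'_t$ approximate $\varphi'_t$ as in \eqref{weakMA}. We may take it piecewise constant in $t$. It is smooth and $\FS$-psh on $Y$. Put $\tilde u=\varphi-\psi'-c(t)$. By \eqref{measures} and \eqref{weakMA}, the integral in \eqref{Ip} differs by $O(\epsilon^a)$ from
$$\int_Y\tilde u|\tilde u|^{p-2}\big(\MA(\psi')-\MA(\varphi)\big)\ge\frac{p-1}n\int_Y|\tilde u|^{p-2}|\partial\tilde u|^2\,\MA(\varphi).$$
The last inequality is integration by parts, where we keep only the term containing $\omega_t^{n-1}$.

For $p=2$, Gronwall's lemma bounds the first and third terms in the statement. The Sobolev inequality then bounds $\|u\|_{L^{2\beta}}$ at some time in $[0,1]$. The case $p=2\beta$ propagates this bound to $[1,L]$.
\end{proof}

\subsection{Linearization at a soliton}
Consider a time slice of a limit flow $(Y,\varphi)$. Let $W^{1,2}$ be the space of functions on $Y_{\reg}$ with $h,dh\in L^2(m)$. Since the potential is bounded, the singular set has zero capacity, so $C_c^\infty(Y_{\reg})$ is dense in $W^{1,2}$. The Sobolev inequality passes to the limit, so $W^{1,2}$ embeds compactly in $L^2$. The next lemma is Futaki's in the smooth case.

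\begin{lem}\label{poincare}
Let $h\in W^{1,2}$ be real with $\int h\,dm=0$. Then $\int h^2dm\le\int|\partial h|^2dm$. If equality holds, then $\zeta=\nabla^{1,0}h$ is holomorphic and ${\rm div}_m\zeta=-h$.
\end{lem}

\begin{proof}
The manifold $Y_{\reg}$ carries a complete K\"ahler metric, and its holomorphic functions are constant. So the $L^2$-estimate \cite{Dem} gives $\inf_c\int|h-c|^2dm\le\int|\bar\partial h|^2dm$ for all complex $h$. In the case of equality, the Euler-Lagrange equation is ${\rm div}_m\zeta=-h$.

For $\chi\in C_c^\infty(Y_{\reg})$ and small $s$, the inequality also holds for $e^{-s\chi}m$ and $\omega+s\ddb\chi$. Differentiating at $s=0$ and integrating by parts, we get
$$\int\chi\,(h^2-|\zeta|^2)\,dm=\int\chi_{i\bar j}\zeta^i\overline{\zeta^j}\,dm=\int\chi\,(h^2-|\zeta|^2+|\bar\partial\zeta|^2)\,dm .$$
Hence $\bar\partial\zeta=0$.
\end{proof}

Let $\mathfrak h$ be the space of those $h$ which give equality. For $h\in\mathfrak h$, the vector field $\zeta$ acts by a derivation on the anticanonical ring of $Y$. Let $e^{sB_h/2}$ be the canonical lifting of the flow of ${\rm Re}\,\zeta$. Since ${\rm Im}\,\zeta$ preserves $\omega$, the function $(e^{sB_h/2})^*\varphi$ is convex in $s$. It also grows at most linearly. Thus
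\begin{align}\label{gauge}
(e^{sB_h/2})^*\varphi-\varphi=\begin{cases}O(s)&\text{uniformly on }Y,\\ sh+o(s)&\text{locally uniformly on }Y_{\reg}.\end{cases}
\end{align}

We call a limit flow $(Z,\varphi)$ a \emph{soliton flow} if $\theta=f_0+H$ lies in $\mathfrak h$ and $\varphi_t=\sigma_t^*\varphi_0$, where $\sigma_t=e^{t\Lambda/2}$ and $\Lambda=B_\theta$. Let $\mathbf T$ be the closure of $e^{\sqrt{-1}\mathbb R\Lambda}$. The imaginary part of the equation ${\rm div}_m\zeta=-h$ shows that every $h\in\mathfrak h$ is $\mathbf T$-invariant.

Fix $a_0>0$ smaller than the exponents in the comparisons above.

\begin{prop}\label{linear}
Let admissible flows $x_i$ and limit flows $x'_i$ converge to the same soliton flow on $Z$. Let $d_i>0$ satisfy
$$\cD_0(x_i,x_i')\le d_i,\qquad d(Y_i,Y_i')^{a_0}=o(d_i).$$
Then for $L\ge1$ we have, along a subsequence,
$$u_i(L)/d_i\to({\rm const}+h+r)\circ\sigma_L,\qquad h\in\mathfrak h,\quad \|h\|_{L^2}\le C_0,\quad \|r\|_{L^2}\le C_0e^{-\lambda L},$$
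where $r$ is orthogonal to $\mathbb R\oplus\mathfrak h$. The convergence is locally uniform on $Z_{\reg}$, and no $L^2$-mass is lost at the singular set. The constant $C_0$ is independent of $Z$ and $L$, and $\lambda>0$ depends only on the soliton.
\end{prop}

\begin{proof}
Near a point of $Z_{\reg}$, a linear projection identifies $Y_i$ and $Y_i'$ with a ball in $\mathbb C^n$. Write $m=e^{-\phi}dV_{\mathbb C^n}$ there. Both flows solve $\dot\phi=\log\det(\phi_{j\bar k})+\phi+H+c_{n,V}$. So $w_i=\phi_i-\phi_i'-c_i(t)$ solves a linear equation $\dot w_i=a_i^{j\bar k}(w_i)_{j\bar k}+w_i$, whose coefficients converge smoothly to the inverse of the soliton metric. Moreover, $w_i-u_i=o(d_i)$.

By Proposition \ref{energy} and interior estimates, $u_i/d_i$ subconverges on $Z_{\reg}\times(0,L]$ to a solution of $\Box u=u$ which lies in $L^\infty_tL^2\cap L^2_tW^{1,2}$. The $L^{2\beta}$-bound excludes loss of mass. Proposition \ref{energy} with $L=1$ gives $\|u(1)\|_{L^2}\le C_0$.

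The function $\hat u(t)=u(t)\circ\sigma_{-t}$ solves $\partial_t\hat u=(\Delta-{\rm Re}\nabla^{1,0}f)\hat u+\hat u$. By density of $C_c^\infty(Z_{\reg})$, it is given by the spectral decomposition of the form $\int|\partial h|^2dm$. The spectrum is discrete. By Lemma \ref{poincare}, the eigenfunctions with eigenvalue at most $1$ span $\mathbb R\oplus\mathfrak h$. The proposition follows.
\end{proof}

\section{The limit at $t=-\infty$}

In this section $\omega_t$ is a noncollapsed ancient solution. It is $A$-bounded by Proposition \ref{perelman}. By \eqref{evolution},
\begin{align}\label{Hsign}
H(\omega_t)\le H_\infty:=\lim_{t\to-\infty}H(\omega_t)<\infty .
\end{align}

\subsection{Choice of embeddings}
Here we follow \cite{CSW}. Let $t_i\to-\infty$, and embed the flows $\omega_{t_i+t}$ by orthonormal bases. On any limit flow $(Z,\varphi)$ we have $H\equiv H_\infty$. So $f+H\in\mathfrak h$ at all times, by \eqref{evolution}. Lemma \ref{poincare} gives $\partial_tf=|\partial f|^2$, which says that $\nabla^{1,0}f$ is independent of $t$. Thus the limit is a soliton flow, and its matrix $\Lambda$ is Hermitian.

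Let $W\in\mathcal U$ be $\mathbf T$-invariant, let $\psi$ be a bounded invariant $\FS$-psh function on $W$, and let $\eta\in\sqrt{-1}\,{\rm Lie}\,\mathbf T$. Put
\begin{align}\label{DH}
\mathcal I_W(\eta)=\int_We^{-\theta_{\eta,\psi}}\MA(\psi),\qquad \theta_{\eta,\psi}=\frac d{ds}\Big|_{s=0}(e^{s\eta/2})^*\psi .
\end{align}
This number depends only on the weights of $\mathbf T$ on the coordinate ring of $W$ \cite{BW}. On $Z$ we have $\mathcal I_Z(\Lambda)=e^{-H_\infty}$ and $\int\theta_{\eta,\varphi}\,dm=0$. So $\Lambda$ is the unique critical point of the strictly convex function $\mathcal I_Z$. It follows that only countably many spectra of $\Lambda$ can occur.

These spectra are the limit points of the spectrum of $-N_t^{-1}\dot N_t$, where $N_t$ is the inner product on $E_1$. So they form a connected set, which must be a point. We fix a diagonal matrix $\Lambda$ with this spectrum and put $\sigma_t=e^{t\Lambda/2}$.

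Using approximate eigenvectors of $N_j^{-1}\dot N_j$, we find $N_j$-orthonormal bases $\mathbf s_j$ with $\mathbf s_{j+1}=(\sigma_1+o(1))\mathbf s_j$ as the integer $j\to-\infty$. For such a sequence, the linear algebra lemma of \cite[Section 2]{CSW} (see also \cite[Lemma 3.3]{WZ23}) gives a fixed basis $\mathbf s$ and matrices $g_j$ commuting with $\Lambda$ such that $g_j\mathbf s=(1+o(1))\mathbf s_j$.

Embed $X$ by $\mathbf s$. Let $x_j=(Y_j,\varphi_j)$ be the admissible flow $\omega_{j+t}$ on $Y_j=g_jX$. Every limit of the $x_j$ is a soliton flow with the matrix $\Lambda$.

Write $g_j=b_j\sigma_j$. Then $\|b_j^{\pm1}\|=e^{o(|j|)}$. In Pl\"ucker coordinates, $\sigma_tX$ converges exponentially to a $\mathbf T$-invariant scheme $W$. Hence $W_j=b_jW$ is $\mathbf T$-invariant, and for some $c>0$,
\begin{align}\label{close}
d(Y_j,W_j)\le Ce^{cj}.
\end{align}
In particular $W\in\mathcal U$. The numbers $J(\sigma_s,W_j)$ and $\mathcal I_{W_j}(\Lambda)$ do not depend on $j$. Passing to a limit, we get
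\begin{align}\label{invariants}
J(\sigma_s,W_j)=1,\qquad \mathcal I_{W_j}(\Lambda)=e^{-H_\infty}.
\end{align}
Below we decrease $c>0$ when necessary.

\subsection{Exponential estimates}

\begin{lem}\label{symmetry}
For $k\in\mathbf T$ and $t\in[0,1]$, we have $|\varphi_{j,t}\circ k-\varphi_{j,t}|\le Ce^{cj}$ on $Y_j$.
\end{lem}

\begin{proof}
The flow $kx_j=(kY_j,\varphi_j\circ k^{-1})$ is admissible. By \eqref{close} we may assume that $d(Y_j,kY_j)^{a_0}=o(e^{cj})$. Let $\delta_j=\sup_k\cD_0(x_j,kx_j)$. We claim that there is $L_0$ such that every sufficiently negative $j$ admits an integer $L\in[1,L_0]$ with
\begin{align}\label{halving}
\delta_{j+L}\le\tfrac12(\delta_j+e^{cj}).
\end{align}

Otherwise there are $j_i\to-\infty$ for which \eqref{halving} fails for all $L\le i$. We may assume that $x_{j_i}$ converges to a soliton flow. Fix $L$ with $C_0e^{-\lambda L}<1/4$. For any $k_i\in\mathbf T$, the flows $k_ix_{j_i}$ have the same limit. So Proposition \ref{linear} applies, with $d_i=\delta_{j_i}+e^{cj_i}$.

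If $\chi$ is smooth and $\mathbf T$-invariant, then \eqref{measures} gives
$$\int\chi\,(\varphi_{j_i,L}-\varphi_{j_i,L}\circ k_i^{-1})\,d\mu_{Y_{j_i}}=o(d_i).$$
So the $\mathbf T$-average of $h+r$ is constant. Since $\mathfrak h$ consists of invariant functions, $h=0$. Hence $\cD_L(x_{j_i},k_ix_{j_i})\le(\frac14+o(1))d_i$. The matrix $g_{j+L}g_j^{-1}$ is bounded and commutes with $\mathbf T$. Thus \eqref{halving} holds for large $i$, which is a contradiction.

Now iterate \eqref{halving}, starting from arbitrarily negative $j$, and use Proposition \ref{energy} at the intermediate times. Since $\delta_j$ is bounded, we get $\delta_j\le Ce^{cj}$. By \eqref{interpolation}, the oscillation of $\varphi_{j,t}\circ k-\varphi_{j,t}$ is exponentially small. So is its mean, by \eqref{measures}.
\end{proof}

\begin{lem}\label{drift}
For $t\in[0,1]$, we have $|\varphi_{j,t}-\sigma_t^*\varphi_{j,0}|\le Ce^{cj}$ on $Y_j$.
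\end{lem}

\begin{proof}
Fix $t$ and write $Y=Y_j$, $\varphi=\varphi_{j,t}$. Take the approximation of Proposition \ref{approx} with $\delta$ a small power of $e^j$, and let $\psi$ be its average over $\mathbf T$. By \eqref{close} and Lemma \ref{symmetry}, $\psi$ is defined near $Y\cup W_j$, satisfies $|\psi-\varphi|\le C\delta$ on $Y\cup W_j$, and still satisfies \eqref{weakMA}.

Choose $s$ comparable to a still smaller power of $e^j$, such that $\delta$ and all the errors caused by \eqref{close} are $O(s^2)$. Put
$$\vartheta=(\sigma_s^*\varphi-\varphi)/s,\qquad\text{so that}\qquad\|\vartheta\|_{C^\alpha}\le C/s .$$
On $W_j$ the function $r\mapsto\sigma_r^*\psi$ is convex, with bounded slope. Hence $\vartheta\ge\theta_{\Lambda,\psi}-Cs$ on $W_j$, and $|\vartheta|\le C$ on $Y\cup W_j$. Apply \eqref{weakMA} to a truncation of $e^{-\vartheta}$. With \eqref{DH} and \eqref{invariants}, this gives
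\begin{align}\label{first}
\int_Ye^{-\vartheta}\MA(\varphi)\le e^{-H_\infty}+Cs .
\end{align}
On the other hand, \eqref{cocycle}, \eqref{measures} and \eqref{invariants} give
$$\int_Ye^{-s\vartheta}dm=J(\sigma_s,Y)^{-1}\int_{\sigma_sY}e^{-\varphi}d\mu_{\sigma_sY}=1+O(s^2).$$
Thus $\int\vartheta\,dm=O(s)$.

Now let $w=\dot\varphi-\vartheta=f+H-\vartheta$. It is bounded, and $\int w\,dm=O(s)$. By \eqref{first} and \eqref{Hsign},
$$\int_Ye^wdm\le e^{H-H_\infty}+Cs\le1+Cs .$$
Therefore $\int w^2dm\le C\int(e^w-1-w)\,dm\le Cs$. Since $\ddot\varphi$ is bounded,
$$\|\varphi_{j,t+s}-\sigma_s^*\varphi_{j,t}\|_{L^1(\mu_Y)}\le Cs^{3/2}.$$
We add up at most $1/s$ of these estimates, composed with suitable $\sigma_r$, $r\in[0,1]$. By \eqref{measures}, each composition costs a bounded factor and an error $O(s^2)$. We obtain $\|\varphi_{j,t}-\sigma_t^*\varphi_{j,0}\|_{L^1}\le Cs^{1/2}$ when $t$ is a multiple of $s$. H\"older continuity gives the lemma.
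\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $G_j$ be the Gram matrix of $\sigma_j\mathbf s$ at time $j$, regarded as a point of the symmetric space ${\rm PGL}(N+1,\mathbb C)/{\rm PU}(N+1)$. By Lemma \ref{drift}, \eqref{cocycle} and \eqref{measures}, the distance between $b_jG_{j+1}b_j^*$ and $b_jG_jb_j^*$ is $O(e^{cj})$. Since $b_j$ acts by an isometry, $G_j$ converges. As $b_jG_jb_j^*\to1$, the $b_j$ are bounded in ${\rm PGL}(N+1,\mathbb C)$.

We may therefore use the embeddings $\sigma_j\mathbf s$ in Lemma \ref{drift}. Summing over $j$, we see that the graphs of the potentials of $(\sigma_t)_*\omega_t$ converge exponentially to a graph over $W$. This graph defines a soliton whose flow is given by $\sigma_t$. The smooth and Gromov-Hausdorff convergence follow from Section 3.

Give the coordinate $z_a$ the weight $-\Lambda_{aa}$. This defines a filtration of $\mathcal R$. In large degrees its graded ring is the coordinate ring of $W$, which is a domain. So the weight of a product is the sum of the weights, and $v(s/s')={\rm wt}(s)-{\rm wt}(s')$ is a valuation. It is special, with $X_v=W$, and $\sigma_t$ agrees with \eqref{sigma} up to scalars. Thus $\omega_t$ emanates from a soliton datum.

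Finally, if $\omega_t$ emanates from any datum $(v,\omega_v)$, then for nonzero $s,s'\in E_1$,
$$v(s/s')=\lim_{t\to-\infty}\frac1t\log\frac{\sup_X|s|^2_{m_t}}{\sup_X|s'|^2_{m_t}} .$$
This holds for all sufficiently divisible $l$. So the solution determines $v$, and hence also $\omega_v$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $(v,\omega_v)$ be a soliton datum and $Z=X_v$. We multiply $\sigma_t=e^{t\Lambda/2}$ by a scalar so that it is the canonical lifting on $Z$. Put $X_t=\sigma_tX$. Then $d(X_t,Z)\le Ce^{ct}$ for $t\le0$.

\begin{lem}\label{mass}
The mass $\mu_{X_t}(X_t)$ is bounded for $t\le0$.
\end{lem}

\begin{proof}
Let $U$ be a small ball around $\Lambda$ in $\sqrt{-1}\,{\rm Lie}\,\mathbf T$. For $\eta\in U$, the varieties $e^{t\eta/2}X$ converge to $Z$ at a uniform exponential rate (cf. \cite[Section 2]{WZ23}). On the cone over $U$, let $M(\eta)$ be the logarithm of the mass of $\mu$ on $e^{-\eta/2}X$. Then $M\ge\log V$.

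By \eqref{cocycle} and \cite{Ber}, $M(\eta)-\log J(e^{-\eta/2},X)$ is concave. The term $\log J$ is bounded, because $J$ is a H\"older continuous cocycle which equals $1$ at $Z$.

A rational ray in the cone defines a special test configuration. Its central fiber is reduced and klt, so by inversion of adjunction it is the only log canonical place of the pair. Hence $M$ is bounded along this ray \cite{BJ}. Choose a rational $\eta\in U$ with $2\eta-\Lambda\in U$. For $r\ge0$, concavity gives
$$M(r\Lambda)\le2M(r\eta)-M(r(2\eta-\Lambda))+C\le C .\qedhere$$
\end{proof}

\begin{lem}\label{start}
There are $A$ and solutions $\omega^i_t$ on $X$ which are $A$-bounded on $[-i-2,\infty)$ and have the following property. For suitable $l$ and $A'$, the flows $\omega^i_{t-i}$ on $X_{-i}$ are admissible, and they converge to the soliton flow $x_Z$ of $\omega_v$.
\end{lem}

\begin{proof}
By \cite{CGZ}, the potential $\varphi_v$ of $\omega_v$ extends to a bounded $\FS$-psh function on $\mathbb CP^N$. Approximate the extension from above by smooth K\"ahler potentials. Restricting them to $Y_i=X_{-i-4}$, with a slowly increasing index, we get uniformly bounded K\"ahler potentials on $Y_i$ which converge to $\varphi_v$ locally uniformly on $Z_{\reg}$. We solve
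$$\dot\varphi=\log(\MA(\varphi)/\mu_{Y_i})+\varphi$$
with these initial values. All constants below are independent of $i$.

By Lemmas \ref{mass} and \ref{alpha}, the uniform Ko{\l}odziej estimate \cite[Theorem A]{DGG} applies on $Y_i$. It says that a K\"ahler potential has bounded oscillation if its Monge-Amp\`ere density is bounded in $L^2(\mu_{Y_i})$. In particular, there are uniformly bounded $\psi_i$ with $\MA(\psi_i)$ proportional to $\mu_{Y_i}$. Comparison with $\psi_i$ bounds $\varphi$ on bounded time intervals. The maximum principle for
$$(1-e^{-t})\dot\varphi-\varphi-nt\qquad\text{and}\qquad\dot\varphi+\varphi-\psi_i-n\log t$$
gives $n\log t-C\le\dot\varphi\le C/t$. So $f$ is bounded on compact subintervals of $(0,\infty)$. There the usual maximum principle arguments \cite{SeT,ST} bound $|\partial f|$, $|R|$ and ${\rm tr}_\omega\FS$.

Next we bound the entropy, using an auxiliary Monge-Amp\`ere equation as in \cite{GPSS}. At time $1$, let $\chi>0$ be smooth with $\|\chi\|_{L^{2n}}\le1$. Solve $\MA(\varphi+\psi)=c(1+\chi^n)\MA(\varphi)$. We may take $0\le\psi\le C$, and the arithmetic-geometric mean inequality gives $\chi\le C(n+\Delta\psi)$. Since $\Delta\psi\ge-n$, integration by parts gives $\int w^2|\partial\psi|^2\le C\|w\|_{W^{1,2}}^2$ for all $w$. Hence
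$$\int\chi w^2\le C\int(n+\Delta\psi)w^2\le C\|w\|^2_{W^{1,2}} .$$
By duality, $\|w\|_{L^{4n/(2n-1)}}\le C\|w\|_{W^{1,2}}$. By Jensen's inequality, $\boldsymbol\mu(\omega_1,\tau)$ is bounded below for $\tau$ in compact subsets of $(0,\infty)$. Now \eqref{monotone} and Remark \ref{forward} show that the flows are $A$-bounded on $[2,\infty)$.

It remains to identify a limit $\varphi_\infty$. It is bounded on bounded time intervals and smooth on $Z_{\reg}\times(0,\infty)$. We have $\dot\varphi\ge n\log t-C$, and $\int\dot\varphi\,d\mu_{Y_i}\le C$ by Jensen's inequality. Together with Hartogs' lemma, these show that $\varphi_\infty(t)\to\varphi_v$ locally uniformly on $Z_{\reg}$ as $t\to0$.

Such a solution is unique (cf. \cite{ST}). Indeed, let $\varphi,\varphi'$ be two of them, and let $\ell\le0$ be an $\FS$-psh function with analytic singularities along the singular set. Apply the maximum principle to $(1-\eta)\varphi+\eta\ell-\varphi'$ and let $\eta\to0$. This gives $\sup(\varphi_t-\varphi'_t)\le\int_0^t\sup(\varphi_s-\varphi'_s)\,ds$, and Gronwall's lemma applies. So the limit is $\sigma_t^*\omega_v$.

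Finally, take time $4$ as the time $-i$, apply $\sigma_4$, and replace $l$ by a multiple suited to $A$. The potentials are bounded and the Gram matrices converge to that of $Z$. So the flows are admissible.
\end{proof}

We take $A'$ larger than the condition number of $x_Z$. Let $\mathcal G$ be a compact neighborhood of the identity in the group of matrices which preserve $Z$ and commute with $\Lambda$. For a solution $\omega$ on $X$ and $g\in\mathcal G$, let $x(t,g)$ denote the flow $\omega_{t+\cdot}$ on $gX_t$. Choose $c>0$ such that $d(gX_t,Z)^{a_0}=o(e^{ct})$.

\begin{lem}\label{trap}
There are an integer $L\ge1$ and constants $\eta,C>0$, $t_*<0$ with the following property. Suppose that $t\le t_*$, $g\in\mathcal G$, the flow $x(t,g)$ is admissible, and $\delta=\cD_0(x(t,g),x_Z)\le\eta$. Then there is $g'=e^{B_h/2}g$, with $h\in\mathfrak h$ and $\|h\|_{L^2}\le C(\delta+e^{ct})$, such that $x(t+L,g')$ is admissible and
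$$\cD_0(x(t+L,g'),x_Z)\le\tfrac12(\delta+e^{ct}).$$
\end{lem}

\begin{proof}
Take $C=C_0$, and fix $L$ with $C_0e^{-\lambda L}<1/4$. Suppose that there are counterexamples $x_i$ with $t_i\to-\infty$ and $\delta_i\to0$. By Proposition \ref{energy}, $x_i\to x_Z$. Apply Proposition \ref{linear} with $x_i'=x_Z$ and $d_i=\delta_i+e^{ct_i}$, and let $h$ be the resulting element of $\mathfrak h$.

By \eqref{gauge}, the $L^2$-distance modulo constants between the potential of $x_i$ at time $L$ and $(e^{d_iB_h/2}\sigma_L)^*\varphi_v$ is at most $(\frac14+o(1))d_i$. Apply the bounded matrix $e^{d_iB_h/2}\sigma_L$ to both. This gives the required inequality for $g_i'=e^{d_iB_h/2}g_i$. The new Gram matrices converge to that of $x_Z$, so the new flows are admissible. This is a contradiction.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{main}]
We first prove existence. Let $i$ be a large multiple of $L$. Apply Lemma \ref{trap} repeatedly to $\omega^i$ at the times $t_k=-i+kL$, starting from $g_0=1$. By Lemma \ref{start}, the initial distance $\delta_0$ tends to $0$ as $i\to\infty$. As long as the lemma applies,
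$$\delta_k\le2^{-k}\delta_0+e^{ct_k},\qquad \|g_k-1\|\le C(\delta_0+e^{ct_k}).$$
After decreasing $t_*$, independently of $i$, these bounds keep $\delta_k\le\eta$ and $g_k\in\mathcal G$. So the iteration continues up to time $t_*$.

On each compact time interval, the $\omega^i$ are now admissible for a bounded family of embeddings of the smooth manifold $X$. Hence a subsequence converges smoothly to an $A$-bounded ancient solution. It is noncollapsed by Proposition \ref{perelman}. For every $t\le t_*$ in $L\mathbb Z$, it satisfies $\cD_0(x(t,g),x_Z)\le Ce^{ct}$ for some $g=1+O(e^{ct})$. By Proposition \ref{energy} and \eqref{interpolation}, it emanates from $(v,\omega_v)$.

For uniqueness, let two noncollapsed solutions emanate from $(v,\omega_v)$. Embed both by $\sigma_t$, and let $\delta(t)$ be the distance $\cD_0$ between the resulting admissible flows. They lie on the same variety, so $\delta(t)$ does not depend on the embedding. By part (1), $\delta(t)\le Ce^{ct}$ for some $c>0$. Choose $L$ with $e^{cL}>3C_0$. By Proposition \ref{linear} and an argument by contradiction, $\delta(t+L)\le3C_0\delta(t)$ for all sufficiently negative $t$. For such $t$,
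$$\delta(t)\le(3C_0)^k\delta(t-kL)\le C(3C_0e^{-cL})^k\to0\qquad(k\to\infty).$$
So the two solutions coincide.
\end{proof}

\section{Spherical manifolds and the projective plane}

The correspondence in Theorem \ref{main} commutes with ${\rm Aut}(X)$. So a solution is invariant under a group of automorphisms if and only if its datum is. In both proofs below we use that the measure $m$ of a soliton is proportional to $e^{-\theta}\omega_v^n$, and that $\int\theta\,dm=0$.

\subsection{Proof of Corollary \ref{spherical}}
A $\mathbf K$-invariant valuation is $\mathbf G$-invariant, so it is a point $v\in\mathcal V_{\mathbb R}$. Every such $v$ is special \cite[Theorem 5.2]{WZ23}. The variety $X_v$ is spherical with moment polytope $\Delta_+$, and its spherical roots are $I=\Sigma\cap v^\perp$ \cite{Del,BM}. By \eqref{sigma}, $\theta=-\langle v,y-\kappa_P\rangle$ on $\Delta_+$.

By the barycenter criterion \cite{Del,LLW,HL2}, $X_v$ carries a soliton with this Hamiltonian if and only if $\int(y-\kappa_P)e^{-\theta}\pi\,dy$ lies in the relative interior of the cone spanned by $I$. This means that $v=v_I$ and that all $c_{I,\gamma}>0$.

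In that case $\mathbf K$ has a fixed point in the symmetric space of Remark \ref{algebraic}. The fixed points form an orbit of the connected centralizer of $\mathbf K$. This centralizer is the torus ${\rm Aut}^{\mathbf G}(X_v)^0$, whose noncompact part is $I^\perp$. \qed

\subsection{Proof of Corollary \ref{plane}}
We begin with an elementary inequality.

\begin{lem}\label{triangle}
Let $\ell=\sum\ell_iy_i$ be an affine function on a triangle with barycentric coordinates $y_0,y_1,y_2$. Let a bar denote the mean for the weight $e^\ell dy$. If $\bar\ell=0$ and $\ell_1,\ell_2\ge0$, then $\bar y_2<2\bar y_1$.
\end{lem}

\begin{proof}
Integrating along rays from a vertex where $\ell$ is largest, we get $\max\ell=\max\ell-\bar\ell\le2$. Hence $\ell_2-\ell_1\le2$. On each segment $y_0={\rm const}$, the mean of $y_1/(y_1+y_2)$ is therefore at least $\frac12-\frac1{e^2-1}>\frac13$.
\end{proof}

Let $(v,\omega_v)$ be a soliton datum on $\mathbb CP^2$ and $Z=X_v$. The trivial valuation gives the Fubini-Study metrics. So we assume that $v$ is nontrivial. Then $\theta$ is not constant, and $Z\not\cong\mathbb CP^2$. By Hacking-Prokhorov \cite{HP}, $Z$ has Picard number one and $K_Z^2=9$, and its singularities are Wahl singularities $\{xy=z^r\}/\mathbb Z_r$. If $Z$ is toric, then $Z=\mathbb P(a^2,b^2,c^2)$ with $a^2+b^2+c^2=3abc$.

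\emph{Step 1. We have $\theta<0$ at every singular point.} The versal $\mathbb Q$-Gorenstein deformation of such a point is $xy=z^r+s$. The weight of $s$ is $r$ times the weight of the form $dx\wedge dy/z^{r-1}$. Each rational $\eta$ near $\Lambda$ defines a smoothing, as in Lemma \ref{mass}, whose classifying map is nonzero and equivariant. So $s$ has positive weight for all such $\eta$, and hence for $\Lambda$. Thus $\sigma_t$ expands volume at this point, which means that $\theta<0$ there.

In particular, $Z$ is smooth where $\theta$ is maximal.

\emph{Step 2. If $Z$ is toric, then $Z=\mathbb P(1,1,4)$.} By Step 1, we may assume that $1=a\le b\le c$. On the moment triangle, the soliton condition for $\ell=-\theta$ says that $(\bar y_0,\bar y_1,\bar y_2)$ is proportional to $(1,b^2,c^2)$. If $b\ge2$, then Step 1 and Lemma \ref{triangle} give $c^2<2b^2$. But the equation $1+b^2+c^2=3bc$ gives $c>2b$. So $b=1$ and $c=2$.

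\emph{Step 3. $Z$ is toric.} Suppose not. Then $\sigma_t$ generates a $\mathbb C^*$-action, and we use the structure theory of $\mathbb C^*$-surfaces \cite{OW}. The chains of orbits from source to sink are parametrized by $\mathbb CP^1$. Since $Z$ is not toric, at least three of these chains are not a single free orbit. The Euler number of $Z$ is $3$, and an isolated source or sink, being a cyclic quotient point, lies on at most two nonfree orbits. It follows that there are three isolated fixed points, two nonfree orbits of orders $2\le p<q$, and one chain $\Gamma\cup\Gamma'$ of two free orbits. The point $\Gamma\cap\Gamma'$ is Gorenstein, hence smooth.

Let $\Gamma$ be the component through the maximum of $\theta$. Then $Z\setminus\Gamma'=\mathbb C^2$, with coordinates $x,y$ of coprime degrees $p,q$, and $\Gamma=\{F=0\}$ for $F=x^q-y^p$. A homogeneous polynomial of degree $e$ which vanishes to order $j$ on $\Gamma$ has order $j-e$ on $\Gamma'$. The section $\partial_x\wedge\partial_y$ has order $p+q$ on $\Gamma'$. So $H^0(Z,K_Z^{-k})$ has a basis consisting of the polynomials
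$$F^{(e-k(p+q))_+}\,x^iy^{i'}\quad\text{of degree }e .$$
As $k\to\infty$, the points $(e/k,i/k)$ equidistribute, with density $1/q$, in the triangle with vertices
$$P_0=(0,0),\qquad P_1=\Big(p+q,\frac{p+q}p\Big),\qquad P_2=\Big(\frac{pq(p+q)}{pq-1},0\Big).$$
The equation $K_Z^2=9$ becomes $(p+q)^2=9(pq-1)$, which implies $q\ge5p$.

On this triangle $\ell=-\theta$ is a positive multiple of $e/k-p-q$. So $\ell_1=0<\ell_2$, and $\bar\ell=0$ gives $\bar y_0=\bar y_2/(pq-1)\le\bar y_2/5$. By Lemma \ref{triangle}, $\bar y_1>1/4$. The weighted mean of $i/k$ is therefore
$$\frac{p+q}p\,\bar y_1>\frac32 .$$
But this number is the weighted expected vanishing order along the invariant prime divisor $\{x=0\}$. On a variety with a soliton it is at most the log discrepancy, which is $1$ \cite{HL2,BLXZ}. This is a contradiction.

\emph{Step 4.} Thus $Z=\mathbb P(1,1,4)$. It carries a ${\rm U}(2)$-invariant soliton, whose vector field is along the rulings of the cone. By Step 1, $\theta$ is maximal on the curve at infinity, which has anticanonical degree $6$. The part of ${\rm gr}_v\mathcal R$ where $v=0$ is the coordinate ring both of this curve and of the center of $v$. So the center is a smooth conic $Q$, and $v=c\,{\rm ord}_Q$ for some $c>0$.

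Conversely, ${\rm ord}_Q$ degenerates $\mathbb CP^2$ to $\mathbb P(1,1,4)$. The soliton condition for $c\,{\rm ord}_Q$ is
$$\int_0^{3/2}(x-1)(3-2x)e^{cx}dx=0 .$$
The integral is negative at $c=0$, so its unique root is positive. For this $v$, the solitons form the space ${\rm GL}(2,\mathbb C)/{\rm U}(2)=\mathbb R\times\mathbb H^3$. Time translation is transitive on $\mathbb R$. The stabilizer ${\rm PGL}(2,\mathbb C)$ of $Q$ is transitive on $\mathbb H^3$, with isotropy group ${\rm SO}(3)$. Since all smooth conics are projectively equivalent, Theorem \ref{main} gives the corollary. \qed

\end{document}
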